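\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sF}{\mathsf{F}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Noncommutative BV-geometry and the conifold gap]{Noncommutative Batalin-Vilkovisky geometry and the conifold gap.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conifold gap conjecture, in all genera, for the B-model invariants which the quantum master equation attaches to the derived category of a projective Calabi-Yau threefold. For every degeneration with smooth total space and ordinary double points, the polar part of the free energy of genus $g\geq 2$ is that of $\frac{B_{2g}}{2g(2g-2)}\sum_j N_j^{2-2g}$, where the $N_j$ are the vanishing periods. We deform the cyclic $A_\infty$-algebra of the nodal threefold to a smooth $\mathbb{Z}/2\mathbb{Z}$-graded one. On the nearby fibres this adds one copy of the \emph{queer} superalgebra for each node. Its contribution is a value of the Kontsevich tau-function, and it cancels the poles of the threefold.
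\end{abstract}

\maketitle

\emph{Notations}. Ground rings are commutative domains containing $\C$. Complexes are $\mathbb{Z}/2\mathbb{Z}$-graded, and additional $\mathbb{Z}$-gradings are homological. We put $R=\C[[t]]$, $K=\C((t))$, and call an element of $K$ \emph{regular} if it lies in $R$. A pair $(g,n)$ always satisfies $n\geq1$ and $2g-2+n>0$. With $B_{2g}$ the Bernoulli numbers, the free energies of the Gaussian matrix model are
\begin{equation*}
G_0(N)=\tfrac12N^2\log N,\quad G_1(N)=-\tfrac1{12}\log N,\quad G_g(N)=\frac{B_{2g}\,N^{2-2g}}{2g(2g-2)}\quad(g\geq2).
\end{equation*}

\section{Categorical invariants and the conifold gap.}

\subsection{Odd inner products.}

Barannikov \cite{B} builds higher genus partition functions from cyclic $A_\infty$-structures and the quantum master equation, and in dimension zero he obtains an extension of the Kontsevich model \cite{K}. Our subject is dimension three. We use the partition function of Costello \cite{Co}, in the form given to it by C\u{a}ld\u{a}raru and Tu \cite{CT}.

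Let $A$ be a strictly unital $A_\infty$-algebra, or a category with finitely many objects, finite and free over a ring $\Lambda$. Let $L$ be its normalized Hochschild complex with reversed parity. The Mukai pairing on $L$ gives a pairing on
\begin{equation*}
\cH=H(L[[u]],b+uB),\qquad (uv,w)=-(v,uw)=u(v,w).
\end{equation*}
We call $L$ \emph{admissible} if it is homotopy equivalent to $H=H(L,b)$, the module $H$ is finite and free with perfect pairing, and $\cH\to H$ is onto. Over a field this holds when $A$ is smooth and its Hodge-to-de Rham spectral sequence degenerates \cite{Sh1}. A \emph{splitting} $s$ is the $\Lambda$-span of a $\Lambda[[u]]$-basis of $\cH$, consisting of even and odd elements, whose Gram matrix does not depend on $u$. The inverse of this matrix is a tensor $C_s\in s\otimes s$.

Suppose that $A$ is cyclic, with an odd inner product. The trace $\langle1,\cdot\rangle$ is a cyclic cocycle, so it is the pairing with an even class $\phi\in\cH$, the \emph{Calabi-Yau class}. Contraction along ribbon graphs makes $L$ an algebra over the dg PROP $\cP$ of chains on the moduli spaces of curves with at least one input \cite{KS,WW}. The string vertices in $\cP$ give a solution of the quantum master equation in the symmetric algebra of cyclic chains. A splitting turns this solution into symmetric, $u$-adically continuous, $\Lambda$-multilinear forms
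\begin{equation*}
F^s_{g,n}:\cH^{\otimes n}\to\Lambda,
\end{equation*}
the \emph{categorical enumerative invariants}. We fix the signs of $u$ and $\phi$ so that they play the roles of $\psi$ and of the unit in Gromov-Witten theory.

\begin{proposition}\label{CT}
(\cite{CT}) Let $L$ be admissible over a field.

(a) Viewed as an operation with one input and $n-1$ outputs, $F^s_{g,n}$ is induced by a universal finite sum, with rational coefficients, of composites of the following: operations from $\cP$; the coefficients of a chain map $S=1+uS_1+\ldots$ from $(L,b)$ to $(L[[u]],b+uB)$ which induces $s$; a primitive $\theta$ of a closed bilinear form, which is built from $S$ and the pairing and vanishes on homology. Any $S$ and $\theta$ may be used.

(b) For another splitting $s'$, the form $F^{s'}_{g,n}$ is the sum over connected stable graphs of genus $g$ with $n$ legs, weighted by $1/|Aut|$, with the forms $F^s$ at the vertices and the propagator $(C_s-C_{s'})/(u_1+u_2)$ on the edges.

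(c) One has $F_{0,3}(\phi,v,w)=(v,w)|_{u=0}$. Multiplying $\phi$ by $\lambda$ multiplies $F_{g,n}$ by $\lambda^{2-2g-n}$. Suppose there is a grading in which $m_k$ has degree $k-2$, the inner product has degree $d$, $u$ has degree $-2$, and $s$ is homogeneous. Then the sum in (a) gives a form of degree $(3-d)(2g-2)+(2-d)n$.
\end{proposition}

In loc.cit.\ $L$ comes from an algebra, but the construction and the proofs of (a) and (b) use the algebra only through the action of $\cP$ on $L$. We apply them to admissible $\cP$-algebras.

Part (a) has two consequences. First, an admissible $L$ over a ring is the sum of $H$ and a contractible complex, so $S$ and $\theta$ exist over $\Lambda$. Thus \emph{the invariants are defined over $\Lambda$ and commute with base change}, and (c) holds over graded rings.

Second, \emph{the invariants are additive}. Over a field, let $L_i\subset L$ be $\cP$-subalgebras, orthogonal in $\cH$, such that $\bigoplus L_i\to L$ is an injective quasi-isomorphism. If $s=\bigoplus s_i$, then $F^s_{g,n}$ is the direct sum of the forms $F^{s_i}_{g,n}$. Indeed, choose $S$ on each $L_i$ and extend it over a contractible complement. If the input lies in $L_i$, every composite in (a) is then computed inside $L_i$.

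\begin{proposition}\label{Morita}
(\cite{AT}) Over a field, for $A$ minimal, smooth and admissible, the forms $F^s_{g,n}$ depend only on the Morita equivalence class of $(A,\phi,s)$.
\end{proposition}

In loc.cit.\ it is assumed that $\phi\in s$; the unitality condition imposed there is empty for odd inner products. To remove the assumption, pass to $A\times A$ with the class $(\phi,\sqrt{-1}\,\phi)$. This class is isotropic and nonzero modulo $u$, so by Gram-Schmidt it lies in some splitting. Invariance for this splitting gives invariance for all splittings by (b), and additivity gives the statement for $A$.

\subsection{Nodal threefolds.}

Let $f:\cX\to T$ be a flat projective morphism from a smooth complex fourfold with trivial canonical bundle to a smooth affine curve. Assume that the fibre $X_0$ over $0\in T$ has ordinary double points $o_1,\ldots,o_r$ and no other singularities, and that the other fibres are smooth and connected, with $h^{0,1}=h^{0,2}=0$. Shrinking $T$, choose an \'etale coordinate $\tau$ vanishing only at $0$. Let $X$ be the fibre over the $K$-point $\tau=t$, and put $H^3=H^3_{dR}(X)$.

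Let $\cV$ be Deligne's extension of the bundle of third cohomology, completed at $0$. It is a free $\C[[\tau]]$-module with Hodge subbundles $\sF^k$ and intersection form $Q$. The periods over the vanishing cycles $\gamma_j$ are flat functionals $\cV\to\C[[\tau]]$. A \emph{conifold frame} is a Lagrangian subspace $U$ of the third cohomology of a nearby fibre, on which all these periods vanish, such that
\begin{equation*}
\cV=\sF^2\oplus U[[\tau]].
\end{equation*}
This makes sense because the monodromy fixes $U$ pointwise. Frames exist: one can take $U=W_2+\overline{\sF^2\cap W_3}$ in the limit mixed Hodge structure.

The Hochschild-Kostant-Rosenberg (HKR) map identifies the even part of $\cH$ for $D^b(X)$ with $\sum_ku^{3-k}\sF^kH^3[[u]]$, and its pairing with a universal constant times $u^{-3}Q(v(u),w(-u))$, see \cite{ST}. The odd part is generated by $HH_0(X)$ and has a unique homogeneous splitting. Choose a generator $\Omega=\alpha_0$ of $\sF^3$ and complete it to a basis $\alpha_0,\ldots,\alpha_h$ of $\sF^2$. Let $\beta^0,\ldots,\beta^h$ be the dual basis of $U[[\tau]]$. Put $k_0=0$, and $k_i=1$ for $i>0$. The elements
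\begin{equation}\label{sU}
u^{k_i}\alpha_i,\qquad u^{3-k_i}\beta^i
\end{equation}
define a splitting $s_U$. With the Calabi-Yau class $\Omega$, and for $\omega_i\in\sF^2$, put
\begin{equation*}
F^X_{g,n}(\omega_1,\ldots,\omega_n)=F^{s_U}_{g,n}(u\omega_1,\ldots,u\omega_n)\in K,\qquad F^X_g=\frac{F^X_{g,1}(\Omega)}{2g-2}\quad(g\geq2).
\end{equation*}
These are the B-model correlators and free energies in the conifold frame.

\begin{theorem}\label{gap}
There is a constant $c\neq0$, the same for all families, with the following property. Put $N_j(\omega)=c\int_{\gamma_j}\omega\in R$ and $N_j=N_j(\Omega)$. Then for every conifold frame, all $(g,n)$ and all $\omega_i\in\sF^2$,
\begin{equation}\label{main}
F^X_{g,n}(\omega_1,\ldots,\omega_n)-(-1)^n\sum_{j=1}^rG_g^{(n)}(N_j)\prod_{i=1}^nN_j(\omega_i)
\end{equation}
is regular. In particular, for every $g\geq2$,
\begin{equation*}
F^X_g=\frac{B_{2g}}{2g(2g-2)}\sum_{j=1}^rN_j^{2-2g}+O(1).
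\end{equation*}
\end{theorem}

Only $c^2$ matters. The case $(0,3)$ fixes it by the pole of the Yukawa coupling, so the periods are normalized as usual, with singular part $\frac12\sum N_j^2\log N_j$ in the prepotential.

The leading term was predicted by Ghoshal and Vafa \cite{GV}. The absence of all other poles is the gap conjecture of Huang, Klemm and Quackenbush \cite{HKQ}. It is the main boundary condition for the holomorphic anomaly equations of \cite{BCOV}, which Shen and Tu \cite{ST} proved for the categorical invariants. The genus one analogue for analytic torsion is in \cite{FLY}. In all genera the gap is known for local $\mathbb{P}^2$ \cite{Br}, for topological recursion and toric mirror curves \cite{IILZ,CCFZ}, and for the Gromov-Witten potentials of the quintic and of the Fermat hypersurfaces of degrees $6$, $8$, $10$ \cite{CGYZ}. Theorem \ref{gap} needs neither a spectral curve nor a mirror, and it allows any Hodge numbers and any number of nodes. It concerns the B-model; we make no comparison with Gromov-Witten invariants.

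The proof shows that $X$, together with one point for each node, forms a theory without poles. The idea of adjoining points to a threefold is close to the one used on the A-side in \cite{CGL}. The idea of extracting relations from the cancellation of poles in Givental's formula comes from \cite{PPZ}.

\section{Colliding critical values.}

\subsection{Scalar curvatures.}

A \emph{category with scalar curvatures} is a strictly unital curved $A_\infty$-category with finitely many objects $E_i$ and with $m_0=w_i\cdot1_{E_i}$, $w_i\in\Lambda$. Since $m_k(\ldots,1,\ldots)=0$ for $k\geq3$, the curvature enters only one of the $A_\infty$-relations, namely $m_1^2=\pm(w_j-w_i)$ on $\Hom(E_i,E_j)$. These scalars cancel along a closed word. Hence the normalized Hochschild complex $L$, defined with direct sums and by the uncurved formulas, is a mixed complex.

If the category is finite, free and cyclic, the usual formulas make $L$ a $\cP$-algebra. Indeed, their verification uses the expressions for $[m_1,m_k]$, $k\geq2$, the invariance of the inner product, and the unit. It does not use $m_1^2=0$. The Hochschild complex of $\End(E_i)$ is a $\cP$-subalgebra, because all faces of the ribbon graphs are inputs, so that only objects occurring in the inputs can label them.

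The next lemma is a variant of the Darboux theorems of \cite{KS,AT}. We describe closed two-forms by sums of commutators, as in \cite{KS,VdB}.

\begin{lemma}\label{Darboux}
Let $A$ be a finite free category with scalar curvatures. Assume that $m_1=0$, or else that $\Lambda=R$, $m_1\equiv0$ modulo $t$, and $m_1=0$ on endomorphisms. Let $\phi$ be an odd cyclic cohomology class such that the pairing $\phi(m_2(a,b))$ is perfect (modulo $t$ in the second case). Then a strictly unital $A_\infty$-isomorphism makes $A$ cyclic, with trace representing $\phi$. The construction respects gradings.
\end{lemma}

\begin{proof}
The $A_\infty$-structure is a square zero derivation $\mathbf{m}$ of the completed path algebra on the coordinates of $\Pi A$. Let $x_0$ be the sum of the coordinates dual to the units, and let $\bar{\cO}$ be the subalgebra on the other coordinates $x_a$. Strict unitality says that $\mathbf{m}x_0-x_0^2$ and $\mathbf{m}x_a-[x_0,x_a]$ lie in $\bar{\cO}$.

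The cyclic cohomology of $\Lambda$ is even, so $\phi$ comes from reduced cyclic cohomology. The latter is computed by the reduced Connes complex, as one sees by filtering by length. So $\phi$ is represented by a series of closed paths $h\in\bar{\cO}$ with
\begin{equation*}
\mu:=\mathbf{m}h=[x_0,h]+\sum_a[x_a,h_a],\qquad h_a\in\bar{\cO}.
\end{equation*}
The series $\mu$ starts with a quadratic term $\mu_2$, which is nondegenerate by assumption. Its next nonzero term, of length $k$, can therefore be removed by adding to the coordinates suitable linear combinations of the terms of length $k-1$ of $h$ and the $h_a$. These lie in $\bar{\cO}$, so the substitution is strictly unital and preserves the shape of $\mu$. In the limit $\mathbf{m}h=\mu_2$. Then $\mathbf{m}\mu_2=0$, which is cyclicity for the inner product $\mu_2$. Comparison of the terms containing $x_0$ shows that $h$ has become the linear function $\langle1,\cdot\rangle$.
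\end{proof}

\begin{lemma}\label{lattice}
Let $(\Lambda,\varpi)$ be $(R,t)$, or the graded ring $(K[\epsilon],\epsilon)$ with $L$ graded. If $L$ is free, and $L/\varpi$ and $L[\varpi^{-1}]$ have homology of the same finite rank with perfect pairings, and $L[\varpi^{-1}]$ is admissible, then $L$ is admissible.
\end{lemma}

\begin{proof}
Choose elements of $H$ forming a basis of $H[\varpi^{-1}]$. Pairing with them embeds $H/\text{torsion}$ in a finite free module, so $H/\text{torsion}$ is free of the generic rank. In the exact sequence $0\to H/\varpi\to H(L/\varpi)\to\ker(\varpi|_H)\to0$ the last term must then vanish. Thus $H$ is free and $L$ is homotopy equivalent to it. The pairing is perfect, because it is so modulo $\varpi$. The differential transferred to $H[[u]]$ vanishes after inverting $\varpi$, so it vanishes.
\end{proof}

\subsection{Matrix factorizations.}

Let $Y$ be a smooth quasi-projective complex variety of odd dimension, and let $W\in\cO(Y)[t]$. Let $Y_R$ be an open subset of $Y\times\operatorname{Spec}R$ containing the closed fibre. Consider finitely many matrix factorizations $E_i$ of $W-w_i$ on $Y_R$, with $w_i\in tR$, and their derived endomorphism algebras $A_i$. We assume:

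\begin{enumerate}
\item[(i)] the support of $E_i$ is proper over $R$, and $H(A_i)$ is a nonzero finite free $R$-module;
\item[(ii)] for $i\neq j$, either $w_i\neq w_j$ or the supports are disjoint over $K$;
\item[(iii)] each $A_i\otimes K$ is smooth and satisfies Hodge-to-de Rham degeneration, the algebra $A'=\End(\bigoplus E_i/t)$ is smooth, and $\dim HH(A')=\sum_i\dim HH(A_i\otimes K)$.
\end{enumerate}

Write $\cH_i$ for the module $\cH$ of $A_i\otimes K$, and $Z$ for the union of the supports. The HKR map of \cite{E} sends negative cyclic classes to $\mathbb{H}_Z(\Omega_Y^\bullet[[u]],ud+dW)$; we choose the sign convention for factorizations which gives this differential. The map is obtained from the inclusion into the curved category of all graded vector bundles with an odd endomorphism, by passing to sheaves of Hochschild complexes of the second kind. It is therefore also defined over $R$, on the category with scalar curvatures formed by all the $E_i$. It lands in cohomology with supports because the $E_i$ are locally contractible off $Z$. For $\alpha\in\mathbb{H}(\Omega_Y^\bullet[t,u],ud+dW)$ define $\sigma(\alpha)=(\sigma_i(\alpha))\in\bigoplus\cH_i$ by
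\begin{equation}\label{sigma}
(\sigma(\alpha),v)=\int\alpha(u)\wedge \mathrm{HKR}(v)(-u),
\end{equation}
where $\int$ is the trace on cohomology with proper supports.

\begin{theorem}\label{regular}
There is an $R[[u]]$-submodule $\cH_R\subset\bigoplus\cH_i$, spanned by a $K[[u]]$-basis, which contains the image of $\sigma$ and on which the pairing is $R[[u]]$-valued and perfect. It has the following property. Let $\phi\in\cH_R$ be even and congruent modulo $(t,u)$ to $\sigma(\mathrm{vol})$, where $\mathrm{vol}$ is a top form with no zeros on the closed fibre of $Z$. Let $s'$ be a splitting of $\cH_R$. Then the invariants $F^{s'}_{g,n}$ of $\prod_iA_i\otimes K$, with Calabi-Yau class $\phi$, are regular on $\cH_R$.
\end{theorem}

\begin{proof}
The \v{C}ech complexes of $\mathcal{H}om(E_i,E_j)$ form a category $\mathcal{C}$ with scalar curvatures, flat over $R$. Let $\widehat{\mathcal{C}}$ be its $t$-adic completion. Write the reduction modulo $t$ of one of its morphism spaces as $H'\oplus C\oplus dC$, with $H'$ the finite-dimensional homology, and lift $C$ to a complete free submodule $\widetilde C$. Then $\widetilde C\oplus d\widetilde C$ is stable under $d$, contractible, and a direct summand as a module. It therefore has a $d$-stable complement, which is finite and free with $d\equiv0$ modulo $t$. On endomorphisms we can take the complement to contain $1$, and there $d=0$ by (i). Summation over trees gives a finite free category $A$ with scalar curvatures, and a strictly unital functor $A\to\widehat{\mathcal{C}}$.

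By (ii), all morphism spaces between different objects become contractible over $K$. So the maps $L(A)\to L(\widehat{\mathcal{C}})\leftarrow L(\mathcal{C})$ are quasi-isomorphisms over $K$. They are quasi-isomorphisms modulo $t$ as well, hence over $R$. For the same reason the Hochschild complexes $L_i\subset L=L(A)$ of the individual objects give a quasi-isomorphism $\bigoplus L_i\otimes K\to L\otimes K$. The summands $\cH_i$ are orthogonal: the pairing of $\cH_i$ with $\cH_j$ factors through the negative cyclic homology of the dg algebra of $K$-linear endomorphisms of $\Hom(E_i,E_j)\otimes K$, see \cite{She}, and this algebra is acyclic.

By (iii) and Lemma \ref{lattice}, $L$ is admissible over $R$. Put $\cH_R=H(L[[u]],b+uB)$. The right side of (\ref{sigma}) lies in $R[[u]]$ for $v\in\cH_R$, so $\sigma(\alpha)\in\cH_R$.

Modulo $t$, the pairing $\phi(m_2(a,b))$ is $\pm\int\mathrm{str}(ab)\,\mathrm{vol}$, which is perfect by Serre duality. By Lemma \ref{Darboux} we may take $A$ cyclic with Calabi-Yau class $\phi$. Then $L$ is an admissible $\cP$-algebra over $R$, and its invariants for $s'$ lie in $R$. Over $K$ the invariants of $L$ agree with those of $\prod A_i\otimes K$ for a splitting $\bigoplus s_i$, by additivity. By Proposition \ref{CT}(b) they agree for $s'$.
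\end{proof}

We shall use two more known facts. Over a field, the HKR map intertwines the connections $\nabla_u$ in the direction of $u$ \cite{E}, and the pairing on $\cH$ is flat for $\nabla_u$ \cite{Sh2}.

\section{The queer superalgebra and the Kontsevich tau-function.}

\subsection{Nondegenerate critical points.}

Let $q(1)=\C[\xi]/(\xi^2-1)$, with $\xi$ odd, be the smallest queer superalgebra. Its Hochschild homology is spanned by $\xi$. Placing $q(1)$ in degree zero, we identify its module $\cH$ with $\Lambda[[u]]$, so that $1$ is homogeneous and $(1,1)=1$. We use the splitting $\Lambda\cdot1$. A Calabi-Yau class is any series $y=\sum y_ku^k$ with $y_0$ invertible. Apply Lemma \ref{Darboux} over $\C[y_0^{\pm1},y_1,\ldots]$, with $\deg y_k=2k$. This gives universal expressions
\begin{equation*}
\Phi_{g,n}(y;v_1,\ldots,v_n)
\end{equation*}
for the invariants, multilinear in the $v_i$ and polynomial in $y_0^{\pm1},y_1,\ldots$. By Proposition \ref{CT}(c) they have degree $2-2g-n$ in $y$. Their total weight is $D=3g-3+n$, where a coefficient of $u^k$ has weight $k$.

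Suppose that $E_i$ is the stabilization of a nondegenerate critical point of $W$ over $K$. After a finite extension of $K$, the algebra $A_i$ is a Clifford algebra Morita equivalent to $q(1)$. Its invariants are $\Phi_{g,n}$, by Proposition \ref{Morita}. Moreover
\begin{equation}\label{phase}
\sigma_i(\alpha)=\mathrm{const}\cdot u^{-\dim Y/2}\int e^{(W-w_i)/u}\alpha,
\end{equation}
where the integral is the stationary phase series at this point and the nonzero constant depends only on $\dim Y$. Indeed, both sides depend only on the class of $\alpha$ in the formal twisted de Rham cohomology. The Morse lemma reduces us to $W=\sum x_a^2$, where this cohomology is generated by $dx$. The class $\sigma_i(dx)$ is nonzero modulo $u$ and is an eigenvector of $u\nabla_u$, so it is constant. The sign ambiguity in (\ref{phase}) is harmless, since $\Phi_{g,n}$ has even total degree in $y,v_1,\ldots,v_n$.

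For $q=\sum q_ku^k$ let
\begin{equation*}
\cF_g(q)=\sum_m\frac1{m!}\int_{\overline{\mathcal{M}}_{g,m}}\prod_{i=1}^m\bigl(q(\psi_i)+\psi_i\bigr),\qquad\cF=\sum_g\cF_g.
\end{equation*}
By the dilaton equation, $\cF_g$ is a power series in $q_0$ over $\mathbb{Q}[q_1^{\pm1},q_2,\ldots]$, homogeneous of degree $2-2g$, apart from the term $-\frac1{24}\log(-q_1)$ in $\cF_1$.

\begin{theorem}\label{point}
$\Phi_{g,n}(y;v_1,\ldots,v_n)=(\partial_{v_1}\cdots\partial_{v_n}\cF_g)(-uy)$.
\end{theorem}

For constant $y$ see \cite{T,AT}. We need arbitrary $y$. The proof shows that both sides satisfy the relations of \cite{PPZ}, and uses polynomiality in the manner of \cite{KLLS}.

\begin{proof}
Denote the right side by $\Phi'_{g,n}$, and put $\Delta=\Phi_{g,n}-\Phi'_{g,n}$. It has the same degree and weight as $\Phi_{g,n}$. We argue by induction on $D$. For $D=0$ both sides equal $v_1(0)v_2(0)v_3(0)/y_0$.

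Take $Y=\mathbb{A}^1$ and $W=p^\ell/\ell-t^{\ell-1}p$, with $\ell\geq3$. The critical points $a$ satisfy $a^{\ell-1}=t^{\ell-1}$ and have distinct critical values. Their stabilizations satisfy (i)-(iii), since modulo $t$ they generate the factorizations of $p^\ell/\ell$, whose Hochschild homology has dimension $\ell-1$. Substituting $p=ae^z$ in (\ref{phase}) gives
\begin{equation*}
\sigma_a(p^b\,dp)=\mathrm{const}\cdot a^{b+1-\ell/2}\,P\Bigl(\ell,b;\frac{u}{(\ell-1)a^\ell}\Bigr),
\end{equation*}
where $P(\ell,b;u)=\sum_kP_k(\ell,b)u^k$ is the stationary phase series, normalized by $P_0=1$, of
\begin{equation*}
\int\exp\Bigl(\frac{e^{\ell z}-\ell e^z+\ell-1}{\ell(\ell-1)u}+(b+1)z\Bigr)dz.
\end{equation*}
The phase is $z^2/2+\ldots$, with coefficients polynomial in $\ell$. So $P_k$ is a polynomial in $\ell$ and $b$, and its leading term in $b$ is $(-b^2/2)^k/k!$.

Let $s'$ be the splitting given by the flat frame of the Frobenius manifold $A_{\ell-1}$. It lies in the image of $\sigma$ and its Gram matrix is constant and invertible, so it is a splitting of $\cH_R$. For integers $b_1,\ldots,b_{n+m}\geq1$ and complex numbers $\nu_i$ take
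\begin{equation*}
\phi=\sigma\Bigl(dp+\sum_{i>n}\nu_ip^{b_i}dp\Bigr),\qquad v_i=\sigma(p^{b_i}dp)\quad(i\leq n).
\end{equation*}
Form the graph sum of Proposition \ref{CT}(b) which passes from the diagonal splitting to $s'$. With $\Phi$ at the vertices it is regular, by Theorem \ref{regular}. So are its Taylor coefficients in $\nu$, since each power of $t$ has a coefficient polynomial in $\nu$. With $\Phi'$ at the vertices it is Givental's formula. Its Taylor coefficients in $\nu$ are then ancestor correlators of $A_{\ell-1}$, with the additional insertions $-u\sigma(p^{b_i}dp)$. These correlators extend holomorphically across the caustic \cite{Gi,Mi}, so they are regular too.

By induction, the two sums differ only in the graphs without edges. The coefficient of $\nu_{n+1}\cdots\nu_{n+m}$ in the difference is a nonzero constant times $\Pi\cdot\sum_aa^e$, where
\begin{gather*}
\Pi=(\partial_y^m\Delta)\bigl(P(\ell,0;u);P(\ell,b_1;u),\ldots,P(\ell,b_{n+m};u)\bigr),\\
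e=\textstyle\sum b_i+(\ell-2)(g-1)-\ell D.
\end{gather*}
Here $\Pi$ is a polynomial in $\ell$ and the $b_i$. If $\sum b_i=D+g-1+k(\ell-1)$, then $e=(\ell-1)(k-2g+2-n)$ and $\sum_aa^e=(\ell-1)t^e$. Hence $\Pi=0$ whenever $k<2g-2+n$.

For $(g,n)=(1,1)$ write $\Delta=c_1v'(0)/y_0+c_2v(0)y_1/y_0^2$. The case $k=m=0$ gives $c_1P_1(\ell,1)+c_2P_1(\ell,0)=0$ for all $\ell$. Since
\begin{equation*}
P_1(\ell,0)=-\tfrac1{24}(\ell-2)(2\ell-1),\qquad P_1(\ell,1)-P_1(\ell,0)=\tfrac12(\ell-2),
\end{equation*}
we get $\Delta=0$.

In all other cases take $k=1$. The allowed integer points are Zariski dense in the hyperplane $\sum b_i=D+g-2+\ell$, so $\Pi$ vanishes on it. Fix $\ell$ and take the terms of top degree $2D$ in the $b_i$. We find that
\begin{equation*}
(\partial_y^m\Delta)\bigl(1;e^{-b_1^2u/2},\ldots,e^{-b_{n+m}^2u/2}\bigr)
\end{equation*}
vanishes for $\sum b_i=0$. This polynomial is even in each $b_i$, so it is divisible by the $2^{n+m-1}$ linear forms $b_1\pm b_2\pm\ldots$. For large $m$ it is therefore zero. The series $e^{-b^2u/2}$ span $\C[u]/u^{D+1}$, so $\partial_y^m\Delta=0$ at $y=1$ for all large $m$. As $\Delta$ is homogeneous of negative degree in $y$, Euler's identity gives the same for all $m$. Thus $\Delta=0$.
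\end{proof}

\subsection{Scalar source.}

Consider the family
\begin{equation}\label{Miwa}
q_k=x\,\delta_{k,0}-N(2k-1)!!\,\lambda^{-2k-1},
\end{equation}
in a formal neighbourhood of $x=N/\lambda$. The second term is the expression for the times of \cite{K} when the source is a scalar $N\times N$ matrix. For $g\geq2$ the next statement amounts to the value of the top kappa polynomial of Kazarian and Norbury \cite{KN}; compare also \cite{YZ}. We include a proof.

\begin{proposition}\label{Barnes}
On the family (\ref{Miwa}) one has $\partial_N^n\cF_g=-G_g^{(n)}(N)$ for all $(g,n)$.
\end{proposition}

\begin{proof}
The string equation $\sum q_{k+1}\partial_k\cF=-q_0^2/2$ and the homogeneity equation $\sum(2k+1)q_k\partial_k\cF=-1/8$ become
\begin{equation*}
\partial_\lambda\cF=\tfrac12\lambda(x-N/\lambda)^2,\qquad(x\partial_x-\lambda\partial_\lambda)\cF=-\tfrac18.
\end{equation*}
Hence, for some series $\varphi=\sum_g\varphi_g(N)$,
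\begin{equation*}
\cF=\tfrac14x^2\lambda^2-Nx\lambda+\tfrac12N^2\log(x\lambda)-\tfrac18\log x+\varphi(N).
\end{equation*}
By \cite{K}, $\mathcal{Z}=e^{\cF}$ is a KdV tau-function. So it satisfies, genus by genus, the differential Fay identity
\begin{equation*}
\frac{\mathcal{Z}\,\mathcal{Z}_{12}}{\mathcal{Z}_1\mathcal{Z}_2}=1+\frac{\partial_{q_0}\log(\mathcal{Z}_2/\mathcal{Z}_1)}{\lambda_2-\lambda_1},
\end{equation*}
where a subscript $i$ denotes the shift of $q_k$ by $-(2k-1)!!\,\lambda_i^{-2k-1}$. Apply it at $N-1$ and let $\lambda_1,\lambda_2\to\lambda$. This gives
\begin{equation*}
\frac{\mathcal{Z}(N+1)\mathcal{Z}(N-1)}{\mathcal{Z}(N)^2}=1+\frac1N\partial_x\partial_\lambda\cF=\frac{x\lambda}N,
\end{equation*}
that is, $\varphi(N+1)-2\varphi(N)+\varphi(N-1)=-\log N$. Therefore
\begin{equation*}
\varphi''=-\frac{\partial_N^2}{4\sinh^2(\partial_N/2)}\log N=-\log N-\sum_{g\geq1}\frac{(2g-1)B_{2g}}{2g}N^{-2g}.
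\end{equation*}
For $g\geq1$ the function $\varphi_g'$ is homogeneous of degree $1-2g$, and the claim follows.
\end{proof}

\section{Proof of the gap.}

\subsection{An auxiliary potential.}

Write $f$ also for the function $\tau\circ f$. On $Y=\cX\times\mathbb{A}^1$ take
\begin{equation*}
W=p(f-t)+\tfrac12\epsilon p^2,
\end{equation*}
where $\epsilon=1$ unless stated otherwise. To obtain $Y_R$, remove the components of $\{f=t\}$ which miss the closed fibre. Over $K$ the critical locus consists of $X=\{p=0,\,f=t\}$, with critical value $0$, and of the nondegenerate points $(o_j,t)$, with critical value $-t^2/2$. At $t=0$ it is supported on $X_0$.

Let $\mathcal{G}=\bigoplus_{i=0}^4\cO(i)$, with $\cO(1)$ sufficiently ample. It generates the perfect complexes on $\cX$ \cite{O}. Let $E_0$ be the tensor product of $\mathcal{G}$ with the rank one factorization $W=p\cdot(f-t+\epsilon p/2)$. For $j=1,\ldots,r$ let $E_j$ be the stabilization of the $R$-point $(o_j,t)$.

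We check (i)-(iii). Condition (ii) is clear. The module $H(A_j)$, $j\geq1$, is free of rank $2^5$. The module $H(A_0)$ is the cohomology of $\mathcal{E}nd\,\mathcal{G}$ on $\{f=t\}$. It is free by Serre vanishing and duality, together with the local freeness of $R^if_*\cO$. This proves (i).

Both over $K$ and at $t=0$, the divisor $W=0$ is the union of two smooth divisors, each isomorphic to an open subset of $\cX$ over the ground field. Their structure sheaves agree up to shift in the singularity category. Hence $E_0$ generates the category of factorizations of $W$ \cite{O}. This category is smooth and proper, and its Hochschild and negative cyclic homology are computed by the twisted de Rham complex near $W=0$ \cite{P,E}.

To count dimensions we use Saito's theorem on direct images \cite{Sa}. It says that the cohomology groups of $(\Omega_{\cX}^\bullet[p,u],ud+p\,df)$ are the Rees modules of the filtered Gauss-Manin $\mathcal{D}$-modules $M^i$ of $f$. Here $p$ acts as $-u\partial_\tau$, and $\tau$ acts as $f+u\partial_p$. The graded modules $\mathrm{gr}\,M^i$ are Cohen-Macaulay. Their cycles on $T^*T$ add up to $\mathsf{b}\,[p=0]+r\,[\tau=0]$, where $\mathsf{b}$ is the sum of the Betti numbers of $X$.

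The twisted de Rham cohomology of $Y$ is computed by the cone of the operator
\begin{equation}\label{op}
u\partial_p+\partial_pW=\tau-t+\epsilon p=\tau-t-\epsilon u\partial_\tau
\end{equation}
on these Rees modules. This operator is injective on $\mathrm{gr}\,M^i$, so its cokernel has no $u$-torsion. This is the degeneration. The line $\tau+p=0$ is transverse to both components of the cycle, so $\dim HH(A')=\mathsf{b}+r$. In the same way $\dim HH(A_0\otimes K)=\mathsf{b}$. This proves (iii).

\subsection{The components of $\sigma$.}

Let $M$ be the middle Gauss-Manin module. Multiplication by $dp$, followed by $\sigma$, maps its Rees module $\bigoplus u^{3-k}\sF^kM$ to $\cH_R$. We denote this map by $\sigma$ too, and compute its components.

\emph{The threefold.} Put $\deg p=-2$ and $\deg\epsilon=2$. Then $A_0$ becomes a $\mathbb{Z}$-graded algebra over $K[\epsilon]$ with free homology. At $\epsilon=0$ it is quasi-isomorphic to $\End(\mathcal{G}|_X)$. By Lemma \ref{lattice} its minimal model is admissible over $K[\epsilon]$, and $\sigma_0$ is defined over $K[\epsilon]$.

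Modulo a given power of $u$, the class $\sigma_0(\alpha)$ depends only on a finite jet of $\alpha$ at $\tau=t$. So, after inverting $u$, we can define $\iota(v)$ for $v\in H^3$ as $\sigma_0$ of the flat extension of $v$ to the formal neighbourhood of $\tau=t$. The map $\sigma_0$ kills the image of (\ref{op}). Expanding $\alpha$ in powers of $\tau-t$ with flat coefficients, we obtain
\begin{equation}\label{heat}
\sigma_0(\alpha)=\iota\bigl(e^{\epsilon u\partial_\tau^2/2}\alpha\,\big|_{\tau=t}\bigr).
\end{equation}

At $\epsilon=0$ the map $\iota$ is a universal nonzero constant times the HKR identification for $X$. To see this, pull the family back along $\tau=t+\zeta\tau'$, take $W=p\tau'$, and pair with $dp\,d\tau'$ times a flat class. The matrix of $\iota$ is then polynomial in $\zeta$. For $\zeta\neq0$ the substitution $(\tau',p)\mapsto(\zeta\tau',p/\zeta)$ shows that it does not depend on $\zeta$. At $\zeta=0$ we have the product of $X$ with a plane, and the claim is the K\"unneth formula for the rank one factorization of $p\tau'$. We rescale $\sigma$ so that the constant is $1$.

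By the graded Nakayama lemma, $\iota$ identifies $H^3((u))$ with the even part of $\cH_0[u^{-1}]$. By homogeneity, $(\iota v,\iota w)\in u^{-3}K[[\epsilon u]]$. At $\epsilon=1$ the classes $\iota(v)$ are eigenvectors of $u\nabla_u$ with a common eigenvalue, because $W$ is a quadratic form in $p$ and $\tau-t$. The pairing is flat, so $(\iota v,\iota w)$ is a fixed power of $u$ times a bilinear form in $v,w$. Hence it equals its value at $\epsilon=0$. We omit $\iota$ from now on. Thus \emph{the pairing on the even part of $\cH_0$ is the same multiple of $u^{-3}Q$ as for $X$}. In particular $U\otimes K((u))$ is isotropic.

\emph{The nodes.} Integrate $e^{pf/u}\alpha$ over the Lefschetz thimble of $o_j$. The result is the formal Laplace transform $\int e^{p\tau/u}\rho_j(\alpha)d\tau$ of a distribution $\rho_j(\alpha)$ on $\tau\geq0$. This distribution is the Taylor series of the period $\int_{\gamma_j}\alpha$, plus a combination of derivatives of the Dirac mass $\delta$. The map $\rho_j$ is $\mathcal{D}$-linear, so it respects the Kashiwara-Malgrange filtration $V^\bullet$.

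We recall from \cite{Sa} that $V^{>-1}M$ is Deligne's extension, with its Hodge filtration. The quotient $\mathrm{gr}_V^{-1}M$ is the vanishing cohomology of the nodes; it has dimension $r$ and is equal to its subspace $\sF^1$. Accordingly, $\rho_j$ has no Dirac terms on $V^{>-1}M$. On $V^{-1}M$ only $\delta$ itself occurs, and its coefficients give the isomorphism $\mathrm{gr}_V^{-1}M\simeq\C^r$.

Now $W+t^2/2=pf+(p-t)^2/2$. The Gaussian integration in $p$ is the operator $e^{-u\partial_p^2/2}$ at $p=t$. So (\ref{phase}) gives, with a universal constant $\kappa\neq0$,
\begin{equation}\label{node}
\sigma_j(\alpha)=\kappa u^{-1}I[\rho_j(\alpha)],\qquad I[\rho]=\frac1u\int_0^\infty e^{(t\tau-\tau^2/2)/u}\rho(\tau)\,d\tau,
\end{equation}
where the integral is expanded at the end point $\tau=0$. In particular
\begin{equation}\label{I}
I[\delta]=\frac1u,\qquad I[1]=-\frac1t\sum_{k\geq0}(2k-1)!!\Bigl(-\frac u{t^2}\Bigr)^k,\qquad I[\tau]=1+tI[1].
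\end{equation}

Modulo any power of $u$, the formulas (\ref{heat}) and (\ref{node}) are continuous for the $\tau$-adic topology on $\alpha$, and $\cH_R$ is $t$-adically closed. So $\sigma$ still takes values in $\cH_R$ when $M$ is replaced by $M\otimes\C[[\tau]]$. We make this replacement. Then $V^{>-1}M=\cV$, and Theorem \ref{regular} applies to $\phi=\sigma(\Omega)$.

\subsection{Two splittings.}

Give a homogeneous class of $A_0$ the weight $\wt=(3-\deg)/2$. Then $H^3$ has weight $0$ and the odd generators have weight $3/2$. Multiplication by $u$ raises the weight by one, and multiplication by $\epsilon$ lowers it by one. By Gram-Schmidt, lift $s_U$ to a homogeneous splitting $s_0$ over $K[\epsilon]$. By Lemma \ref{Darboux}, take a graded cyclic model with Calabi-Yau class $\sigma_0(\Omega)$. Proposition \ref{CT}(c), with $d=3$, shows that $F^{s_0}_{g,n}(v_1,\ldots,v_n)\in K[\epsilon]$ is a multiple of $\epsilon^{-\sum(\wt v_i-1)}$ by an element of $K$. Consequently
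\begin{gather}
F^{s_0}_{g,n}(v_1,\ldots,v_n)=0\quad\text{if }\textstyle\sum_i(\wt v_i-1)>0,\label{vanish}\\
F^{s_0}_{g,n}(\sigma_0(u\omega_1),\ldots,\sigma_0(u\omega_n))=F^X_{g,n}(\omega_1,\ldots,\omega_n)\quad\text{for }\omega_i\in\sF^2.\label{same}
\end{gather}

Return to $\epsilon=1$. The products of powers of $u$ with the homogeneous basis of $s_0$ form a topological $K$-basis of $\cH_0$, and we keep their weights. The leading terms of the even ones are linearly independent. So an element of $\cH_0\cap u^kH^3[[u]]$ involves only basis elements of weight at least $k$. The same holds for tensors, with the total order in $u_1,u_2$ and the total weight. Let $s$ be the direct sum of $s_0$ and the standard splittings at the nodes.

\begin{proposition}\label{triangular}
There is a splitting $s'$ of $\cH_R$ such that the propagator from $s$ to $s'$ has the following form. Its components between two nodes vanish. In its components between $\cH_0$ and a node, the end in $\cH_0$ has weight at least $2$. Its component in $\cH_0\widehat\otimes\cH_0$ has total weight at least $3$.
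\end{proposition}

\begin{proof}
The odd part of $\cH_R$ lies in $\cH_0$ and has weights at least $3/2$, so any splitting of it will do. We treat the even part.

Choose $\eta_j\in\sF^1V^{-1}M$ such that the coefficient of $\delta$ in $\rho_l(\eta_j)$ is $\delta_{lj}/\kappa$. The connection on $\cV/U[[\tau]]$ has no pole. Hence on the punctured disc $\eta_j$ lies in $\sF^2\oplus U((\tau))$, where $\sF^2\subset\cV$. Subtract from $\eta_j$ its component in $\sF^2$. Then all its vanishing periods are zero, so $\rho_l(\eta_j)=\delta_{lj}\,\delta/\kappa$ exactly. Consider the following elements of $\cH_R$:
\begin{equation*}
\mathbf{a}_i=\sigma(u^{k_i}\alpha_i),\qquad\mathbf{b}^i=\sigma(u^{3-k_i}\beta^i),\qquad\mathbf{e}_j=\sigma(u^2\eta_j).
\end{equation*}
By (\ref{node}), the $\mathbf{b}^i$ have no components at the nodes, and $\mathbf{e}_j$ has the component $\delta_{lj}$ at $o_l$. By (\ref{heat}), the components of $\mathbf{b}^i$ and $\mathbf{e}_j$ in $\cH_0$ lie in $u^2U\otimes K[[u]]$, since $U$ is flat. Therefore
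\begin{equation*}
(\mathbf{b}^i,\mathbf{b}^l)=(\mathbf{b}^i,\mathbf{e}_j)=0,\qquad(\mathbf{e}_j,\mathbf{e}_l)=\delta_{jl},\qquad(\mathbf{a}_i,\mathbf{b}^l)=u^{k_i-k_l}(c_i\delta_{il}+O(u)),
\end{equation*}
with nonzero complex numbers $c_i$. The last matrix has entries in $R[[u]]$ and is triangular modulo $u$, so it is invertible over $R[[u]]$.

We modify the $\mathbf{a}_i$ in three steps, all over $R[[u]]$. First apply a matrix with entries $u^{k_i-k_l}(\delta_{il}+O(u))$, to obtain $(\mathbf{a}_i,\mathbf{b}^l)=c_i\delta_{il}$. Next subtract multiples of the $\mathbf{e}_j$, to obtain $(\mathbf{a}_i,\mathbf{e}_j)=0$. Finally subtract multiples of the $\mathbf{b}^l$, to obtain $(\mathbf{a}_i,\mathbf{a}_l)=0$. Since $k_i\leq1$, the component of $\mathbf{a}_i$ in $\cH_0$ is still $u^{k_i}(\alpha_i+O(u))$.

The Gram matrix is now constant and invertible, and the number $2h+2+r$ of our elements is the rank of the even part of $\cH_R$. So they define a splitting, with
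\begin{equation*}
C_{s'}=\sum_j\mathbf{e}_j\otimes\mathbf{e}_j+\sum_ic_i^{-1}(\mathbf{a}_i\otimes\mathbf{b}^i+\mathbf{b}^i\otimes\mathbf{a}_i).
\end{equation*}
Between two nodes this tensor agrees with $C_s$. Between $\cH_0$ and a node it is divisible by $u_1^2$ in $H^3[[u_1,u_2]]$, and remains so after division by $u_1+u_2$. In $\cH_0\widehat\otimes\cH_0$, both $C_s$ and $C_{s'}$ agree with the tensor of (\ref{sU}) up to terms of total order at least $4$. Division by $u_1+u_2$ leaves total order at least $3$.
\end{proof}

\subsection{Cancellation of the poles.}

\begin{proof}[Proof of Theorem \ref{gap}]
By Theorem \ref{regular}, the invariant $F^{s'}_{g,n}(\sigma(u\omega_1),\ldots,\sigma(u\omega_n))$ is regular. Expand it by Proposition \ref{CT}(b) in terms of $F^s$. By additivity, each vertex belongs either to $A_0$ or to a node.

Consider the sum of $\wt-1$ over all half-edges and legs at the vertices belonging to $A_0$. The legs contribute nonnegative amounts. By Proposition \ref{triangular}, every edge contributes a positive amount. So if a graph has an edge, one of its vertices vanishes by (\ref{vanish}). Only the graphs without edges remain. By (\ref{same}) and (\ref{node}), we conclude that
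\begin{equation}\label{key}
F^X_{g,n}(\omega_1,\ldots,\omega_n)+\sum_{j=1}^rJ_{g,n}\Bigl(\int_{\gamma_j}\Omega;\int_{\gamma_j}\omega_1,\ldots,\int_{\gamma_j}\omega_n\Bigr)\in R.
\end{equation}
Here, for $\pi\in\tau\,\C[[\tau]]^\times$ and $\pi_i\in\C[[\tau]]$, we have put
\begin{equation*}
J_{g,n}(\pi;\pi_1,\ldots,\pi_n)=\Phi_{g,n}\bigl(\kappa u^{-1}I[\pi];\kappa I[\pi_1],\ldots,\kappa I[\pi_n]\bigr).
\end{equation*}
This expression does not depend on the family.

Put $c=-\sqrt{-1}\,\kappa$. By (\ref{I}), the series $q=-\kappa I[\tau+z]$ is the member of (\ref{Miwa}) with $\lambda=\sqrt{-1}\,t$, $x=-\kappa$ and $N=c(t+z)$. Also $\kappa I[1]=-\partial_zq$. Theorem \ref{point} and Proposition \ref{Barnes} therefore give
\begin{equation}\label{special}
J_{g,n}(\tau;1,\ldots,1)=-(-c)^nG_g^{(n)}(ct).
\end{equation}

Suppose first that $r=1$. The period of $\Omega$ has a simple zero, so we can rescale $\Omega$ to have period $\tau$. The period is a nonzero flat functional on $\cV/U[[\tau]]\simeq\sF^2$, so there is $\omega\in\sF^2$ with period $1$. By (\ref{key}) and (\ref{special}), the expression (\ref{main}) is regular for this $\Omega$ and for $\omega_i=\omega$.

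Now replace $\Omega$ by $(\pi/\tau)\Omega$ and $\omega_i$ by $\pi_i\omega$, keeping the splitting $s_U$. Both terms of (\ref{main}) are multiplied by $(\pi(t)/t)^{2-2g-n}\prod\pi_i(t)$, so (\ref{main}) stays regular. Applying (\ref{key}) to the new data, we obtain
\begin{equation}\label{local}
J_{g,n}(\pi;\pi_1,\ldots,\pi_n)+(-c)^nG_g^{(n)}(c\pi(t))\prod_i\pi_i(t)\in R.
\end{equation}
Families with $r=1$ exist, for example a Lefschetz pencil of quintics near a singular fibre. So (\ref{local}) holds for all $\pi$ and $\pi_i$. For an arbitrary family, substitute (\ref{local}) into (\ref{key}) at each node. This proves that (\ref{main}) is regular. The formula for $F_g^X$ is the case $n=1$, $\omega_1=\Omega$, since $-NG_g'(N)=(2g-2)G_g(N)$.
\end{proof}

\end{document}
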